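\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{condition}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title[Stably birational cubic threefolds]{Elliptic curves on Fano surfaces and stably birational cubic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A very general cubic threefold is determined by its stable birational type. We show that this fails for the cubics whose Fano surface contains two disjoint elliptic curves: each of them is stably birational to a dual cubic, which is in general a different one. It follows that the stable birational type of the cubic $f(x,y,z)+v^{3}+w^{3}=0$ is invariant under $3$-isogenies of the curve $f=0$. In particular, the Fermat cubic threefold is stably birational to infinitely many smooth cubic threefolds. We also obtain two families of stably rational cubic threefolds.
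\end{abstract}

\maketitle

\section{Introduction.}

Two smooth complex cubic threefolds that are birational are isomorphic, by the work of Clemens and Griffiths \cite{CG}. One may ask what remains of this statement after multiplication by a projective space. Recall that two varieties $F$ and $F'$ of the same dimension are stably birational if $F\times\PP^{N}$ and $F'\times\PP^{N}$ are birational for some $N$.

Engel, de Gaay Fortman and Schreieder \cite{EGS} proved that a very general cubic threefold is not stably rational. From their work, Voisin deduced:

\begin{thm}\label{voisin}
\cite[Thm. 1.3]{V} A smooth cubic threefold that is stably birational to a very general cubic threefold $F$ is isomorphic to $F$.
\end{thm}

In the other direction, Tschinkel and Zhang \cite{TZ} found the first stably rational smooth cubic threefolds. As far as we know, the stably rational cubics are the only known exceptions to the conclusion of Theorem \ref{voisin}.

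In this paper, we find further exceptions among the cubics studied by Roulleau \cite{R}, who classified the configurations of elliptic curves on the Fano surface of lines of a cubic threefold. The cubics whose Fano surface contains two disjoint elliptic curves form a $4$ dimensional family, which contains $7$ of his $10$ configurations. They can be written
\[
F(g,l)=\{u_{1}u_{2}u_{3}=g(z),\quad u_{1}+u_{2}+u_{3}=3l(z)\},
\]
where $g$ is a cubic form and $l$ is a linear form in $z=(z_{1},z_{2},z_{3})$.

\begin{defn}\label{dual}
The dual of $F=F(g,l)$ is the cubic $F^{\dagger}=F(g^{\dagger},l)$, where $g^{\dagger}=l^{3}-g$.
\end{defn}

For an elliptic curve $E$ with plane model $\{f(x,y,z)=0\}$, let $F_{E}$ be the cubic threefold $\{f(x,y,z)+v^{3}+w^{3}=0\}$. We prove the following:

\begin{thm}\label{main}
A) Let $F$ be a smooth cubic threefold whose Fano surface contains two disjoint elliptic curves. The dual cubic $F^{\dagger}$ is smooth and $F\times\PP^{24}$ is birational to $F^{\dagger}\times\PP^{24}$. For $F$ general in this family, $F$ and $F^{\dagger}$ are not birational.

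B) Let $l=z_{1}+\alpha z_{2}+\beta z_{3}$, with $\alpha,\beta\in\CC$. When they are smooth, the cubics
\begin{align}
x^{3}+y^{3}+z_{1}^{3}+z_{2}^{3}+z_{3}^{3}&=3xyl,\label{fam1}\\
x^{3}+y^{3}+l^{3}-z_{1}^{3}-z_{2}^{3}-z_{3}^{3}&=3xyl\label{fam2}
\end{align}
are stably rational. They form two distinct $2$ dimensional families in the moduli space. The product of \eqref{fam1} with $\PP^{2}$ is rational.

C) If two elliptic curves $E$ and $E'$ are linked by an isogeny whose degree is a power of $3$, then $F_{E}\times\PP^{24}$ is birational to $F_{E'}\times\PP^{24}$. Each cubic $F_{E}$, and in particular the Fermat cubic, is thus stably birational to infinitely many pairwise non-birational smooth cubic threefolds.
\end{thm}

The birational equivalences in A), B) and C) hold for cubic hypersurfaces of every dimension $n\geq3$: see the Duality Theorem \ref{duality} and Theorems \ref{strat} and \ref{isogeny}. We do not claim that the integer $24$ is optimal. The factor $\PP^{2}$ in B) is optimal, since Gong and Xu \cite{GX} proved that the product of a smooth cubic threefold with $\PP^{1}$ is never rational.

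Yang, Yu and Zhu \cite[\S2.3]{YYZ} observed that the quotient of $F$ by the cyclic permutation of the $u_{i}$ is birational to a smooth cubic; this cubic is $F^{\dagger}$. What we add is that taking this quotient does not change the stable birational type. To prove it, we fibre $F$ and $F^{\dagger}$ in quartic del Pezzo surfaces and compare the universal torsors of the two generic fibres. The use of torsors in questions of stable rationality is due to Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCSS}, and we rely on the rationality theorem of \cite{TZ}. In those two papers the generic fibre is itself stably rational, which we do not require for A).

The last section is about the cubics $F_{E}$. This is the family in which Roulleau found intermediate Jacobians isomorphic to products of elliptic curves. Its members are universally $CH_{0}$-trivial \cite{CT}. We do not decide whether they are stably rational, nor whether the stably rational cubic threefolds are dense in the moduli space, a question raised in \cite{TZ}.

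\section{Properties of the cubics and of universal torsors.}

\subsection{The cubics $F(g,l)$ and their duals.}

Let $k$ be a field containing $\CC$ and let $\omega$ be a primitive third root of unity. We allow $g$ and $l$ to be forms over $k$ in $n\geq2$ variables. Then $F(g,l)$ is a cubic hypersurface of dimension $n$ and Definition \ref{dual} still makes sense. We have $g^{\dagger\dagger}=g$. Let us put $u_{i}=l+\omega^{i}x+\omega^{2i}y$. Since $u_{1}u_{2}u_{3}=l^{3}+x^{3}+y^{3}-3xyl$, we get:
\begin{equation}\label{xy}
F(g,l)=\{x^{3}+y^{3}-3xy\,l(z)+g^{\dagger}(z)=0\}\hookrightarrow\PP^{n+1}.
\end{equation}
The following lemma is essentially in \cite[\S2.3]{YYZ}.

\begin{lem}\label{smooth}
a) The cubic $F=F(g,l)$ is smooth if and only if the forms $g$ and $g^{\dagger}$ are both nonsingular. Hence $F$ is smooth if and only if $F^{\dagger}$ is.

b) In that case, there are dominant rational maps $F\dashrightarrow F^{\dagger}$ and $F^{\dagger}\dashrightarrow F$ of degree $3$.
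\end{lem}

\begin{proof}
a) A point $(u,z)$ of $F$ is singular if and only if there is a scalar $\mu$ with
\[
u_{2}u_{3}=u_{1}u_{3}=u_{1}u_{2}=\mu,\qquad dg(z)=3\mu\,dl.
\]
If $\mu=0$, two of the $u_{i}$ vanish and the third one is $3l(z)$. Thus $z\neq0$, and $z$ is a singular point of $g$. If $\mu\neq0$, then $u_{1}=u_{2}=u_{3}=l(z)\neq0$ and $z$ is a singular point of $g^{\dagger}$. Conversely, a singular point $z$ of $g$ (resp. $g^{\dagger}$) gives the singular point $(3l,0,0,z)$ (resp. $(l,l,l,z)$) of $F$.

b) To a point of \eqref{xy} we associate
\begin{equation}\label{psi}
(u_{1},u_{2},u_{3},z)=\Bigl(\frac{x^{2}}{y},\ \frac{y^{2}}{x},\ 3l-\frac{x^{2}}{y}-\frac{y^{2}}{x},\ z\Bigr).
\end{equation}
Here $u_{1}u_{2}u_{3}=3xyl-x^{3}-y^{3}=g^{\dagger}$, so this is a point of $F^{\dagger}$. As $x^{3}=u_{1}^{2}u_{2}$ and $y=x^{2}/u_{1}$, the map has degree $3$: it is the quotient by $(x,y,z)\mapsto(\omega x,\omega^{2}y,z)$. The second map is obtained by exchanging $g$ and $g^{\dagger}$.
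\end{proof}

\subsection{The elliptic curves on the Fano surface.}\label{fano}

In this paragraph $k=\CC$ and $n=3$. Let $F$ be a smooth cubic threefold and let $S$ be its Fano surface. We use the following results of \cite[\S3]{R}.

The elliptic curves on $S$ correspond to the hyperplane sections of $F$ that are cones, and each curve is isomorphic to the base of its cone. Each curve defines a reflection of order $2$ of $\CC^{5}$ preserving $F$. Two curves are disjoint exactly when their reflections do not commute. These then generate a group $G(3,3,2)\simeq\Sigma_{3}$, and $F$ has an equation \eqref{xy} in which this group permutes the $u_{i}$. If the group $G_{S}$ generated by all these reflections strictly contains $G(3,3,2)$, it is one of:
\begin{equation}\label{list}
\begin{gathered}
\Sigma_{4},\quad\Sigma_{5},\quad G(3,3,5),\quad G(3,3,2)\times[\,]^{2},\\
G(3,3,2)\times G(3,3,2),\quad G(3,3,3)\times G(3,3,2),
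\end{gathered}
\end{equation}
where $[\,]^{2}$ is the group generated by one reflection of order $2$.

Conversely, the three sections $\{u_{i}=0\}$ of $F(g,l)$ are cones over the curve $\{g=0\}$, and they give three disjoint elliptic curves on $S$. Since $F$ has finitely many automorphisms, it comes from finitely many pairs $(g,l)$ modulo $GL_{3}(\CC)$. The cubics $F(g,l)$ thus depend on $10+3-9=4$ moduli.

\begin{lem}\label{allcurves}
Suppose that $F=F(g,l)$ is smooth and that no reflection of order $2$ of $\CC^{3}$ preserves both $g$ and $l$. Then every elliptic curve on $S$ is isomorphic to $\{g=0\}$.
\end{lem}

\begin{proof}
If $G_{S}$ is $G(3,3,2)$ or $\Sigma_{4}$, its reflections are conjugate, so the elliptic curves are all isomorphic. In each of the other groups of \eqref{list}, two non-commuting reflections both commute with some third reflection. A reflection that commutes with the permutations of the $u_{i}$ acts on the plane $(x,y)$ by a scalar, hence trivially. It is therefore a reflection in the variables $z$. As it preserves \eqref{xy}, it preserves $l$ and $g$, which is excluded.
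\end{proof}

\subsection{Main properties of universal torsors.}

The reference for this paragraph is \cite{CTS}. Let $k$ be a field of characteristic $0$ and let $V$ be a smooth projective geometrically rational surface over $k$ with $V(k)\neq\emptyset$. For a torus $G$ with character module $\widehat{G}$, there is an exact sequence
\begin{equation}\label{type}
0\rightarrow H^{1}(k,G)\rightarrow H^{1}(V,G)\rightarrow\mathrm{Hom}_{\mathrm{Gal}}(\widehat{G},\Pic\overline{V})\rightarrow0,
\end{equation}
in which the image of a torsor is called its type. The N\'eron--Severi torus $T$ of $V$ is defined by $\widehat{T}=\Pic\overline{V}$. A universal torsor is a $T$-torsor $\cT\rightarrow V$ whose type is the identity.

Let us fix such a torsor. For an extension $K/k$ and a point $p\in V(K)$, we denote by $[p]\in H^{1}(K,T)$ the class of the fibre of $\cT$ at $p$, and by $\cT^{[p]}\rightarrow V_{K}$ the torsor of class $[\cT]-[p]$. It is a universal torsor of $V_{K}$, and it has a $K$-point above $p$.

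\begin{thm}\label{TZ}
\cite[Thm. 1.1]{TZ} Let $K$ be a field of characteristic $0$. A universal torsor over a smooth quartic del Pezzo surface over $K$ is $K$-rational as soon as it has a $K$-point.
\end{thm}

A torus $P$ is quasi-trivial if $\widehat{P}$ is a permutation module. Such a torus is rational and satisfies $H^{1}(K,P)=0$ for all $K/k$.

Let $V'$ be a second surface as above, with N\'eron--Severi torus $T'$ and a fixed universal torsor $\cT'$.

\begin{lem}\label{funct}
Let $\psi:V\dashrightarrow V'$ be a dominant rational map of degree $d$. There exist homomorphisms $a:T\rightarrow T'$ and $b:T'\rightarrow T$, a class $\gamma\in H^{1}(k,T')$ and a dense open set $U\subset V$ such that, for all $K/k$:

a) $[\psi(p)]=a_{*}[p]+\gamma$ for $p\in U(K)$;

b) $a_{*}b_{*}$ is the multiplication by $d$ on $H^{1}(K,T')$.
\end{lem}

\begin{proof}
Let $\pi:W\rightarrow V$ be a sequence of blow-ups such that $\varphi=\psi\pi$ is a morphism, and let $U$ be the open set over which $\pi$ is an isomorphism. We have
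\[
\Pic\overline{W}=\pi^{*}\Pic\overline{V}\oplus N,
\]
where $N$ is the permutation module on the exceptional curves. Let $p_{N}=1-\pi^{*}\pi_{*}$ be the projection onto $N$. We define $a$ and $b$ as the duals of $\pi_{*}\varphi^{*}$ and $\varphi_{*}\pi^{*}$.

The $T'$-torsor $\varphi^{*}\cT'-\pi^{*}a_{*}\cT$ has type $p_{N}\varphi^{*}$, which factors through $N$. The exceptional curves define a torsor of type $N\hookrightarrow\Pic\overline{W}$ that is trivial over $U$. By \eqref{type} applied to $W$, our torsor differs from a push-forward of this one by a constant class $\gamma$. This gives a).

The homomorphism $ab$ is dual to $\varphi_{*}\pi^{*}\pi_{*}\varphi^{*}=d-\varphi_{*}p_{N}\varphi^{*}$. Hence $d-ab$ factors through a quasi-trivial torus, which gives b).
\end{proof}

\section{Stable birational equivalence of dual cubics.}

\subsection{Del Pezzo surfaces that dominate each other.}

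We consider surfaces over a field $k$ of characteristic $0$ which satisfy:

\begin{condition}\label{hyp}
The surface $V$ is a smooth quartic del Pezzo surface with a $k$-point. Its N\'eron--Severi torus $T$ is $k$-rational, and $2H^{1}(K,T)=0$ for every extension $K/k$.
\end{condition}

\begin{prop}\label{criterion}
Let $V$ and $V'$ satisfy Hypothesis \ref{hyp}. Suppose that there are dominant rational maps $\psi:V\dashrightarrow V'$ and $\psi':V'\dashrightarrow V$ of odd degree. Then $V\times\PP^{24}$ and $V'\times\PP^{24}$ are $k$-birational.
\end{prop}

Let us prove Proposition \ref{criterion}. Lemma \ref{funct} associates $(a,\gamma)$ to $\psi$ and $(a',\gamma')$ to $\psi'$. After twisting $\cT'$, we can suppose that $\gamma=0$.

\begin{lem}\label{classes}
a) For every $K/k$, the map $a_{*}:H^{1}(K,T)\rightarrow H^{1}(K,T')$ is bijective.

b) Let $K=k(V')$ and let $\eta'\in V'(K)$ be the generic point. There is a point $p\in V(K)$ such that $a_{*}[p]=[\eta']$.
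\end{lem}

\begin{proof}
The degrees are odd and the two groups are killed by $2$, so $a_{*}$ and $a'_{*}$ are surjective by Lemma \ref{funct} b). The ring $\End(T)$ acts on $H^{1}(K,T)$ through the finite ring $\End(T)/2$. Two distinct powers of $a'_{*}a_{*}$ are therefore equal. Since this map is surjective, it is an automorphism of finite order. This proves a). In the same way, $a_{*}a'_{*}$ has finite order, say $s$.

Let $h$ be the affine map $\xi\mapsto a_{*}(a'_{*}\xi+\gamma')$ of $H^{1}(K,T')$. Then $h^{s}$ is a translation, so $h^{2s}$ is the identity. The maps $\psi$ and $\psi'$ are dominant, hence the successive images of $\eta'$ are defined and lie in every dense open set defined over $k$. By Lemma \ref{funct} a), the point $p=\psi'(\psi\psi')^{2s-1}(\eta')$ satisfies
\[
a_{*}[p]=h^{2s}([\eta'])=[\eta'].\qedhere
\]
\end{proof}

The $16$ lines of $\overline{V}$ generate $\Pic\overline{V}$. This gives an embedding $i:T\hookrightarrow P$ into a quasi-trivial torus of dimension $16$. Let us put
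\[
G=T'\times P,\qquad j=(a,i):T\hookrightarrow G,\qquad Q=G/j(T).
\]
By Lemma \ref{classes} a), the map $j_{*}:H^{1}(K,T)\rightarrow H^{1}(K,G)=H^{1}(K,T')$ is injective. Thus $G(K)\rightarrow Q(K)$ is onto for all $K$. Taking $K=k(Q)$, we get a rational section $\sigma$ of $G\rightarrow Q$, so that $T\times Q$ is birational to $G$. The tori $T$ and $G$ are rational and $\dim T=6$. Hence:
\begin{equation}\label{Q}
Q\times\PP^{6}\ \text{ is $k$-rational.}
\end{equation}

Consider the $G$-torsors $\mathcal{A}=j_{*}\cT$ over $V$ and $\mathcal{B}=\cT'\times P$ over $V'$. Let
\[
Y=\mathrm{Isom}_{G}(pr_{1}^{*}\mathcal{A},pr_{2}^{*}\mathcal{B})\longrightarrow V\times V'.
\]
This is a $G$-torsor, hence a geometrically integral variety of dimension $4+6+16=26$. We compute the generic fibres of its two projections.

\textbf{The projection onto $V$.} Let $K=k(V)$ and let $\eta$ be the generic point. The class of $\mathcal{A}_{\eta}$ is $a_{*}[\eta]=[\psi(\eta)]$. The generic fibre $\mathrm{Isom}_{G}(\mathcal{A}_{\eta},\mathcal{B}_{K})$ is thus isomorphic to $(\cT')^{[\psi(\eta)]}\times P_{K}$. It is $K$-rational by Theorem \ref{TZ}.

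\textbf{The projection onto $V'$.} Let $K=k(V')$ and let $p\in V(K)$ be the point given by Lemma \ref{classes} b). The class of $\mathcal{B}_{\eta'}$ is $j_{*}[p]$. The generic fibre is thus isomorphic to
\[
\mathrm{Isom}_{G}(\mathcal{B}_{\eta'},\mathcal{A}_{K})\simeq j_{*}\cT^{[p]}=\cT^{[p]}\times^{T}G.
\]
The map $(\tau,q)\mapsto(\tau,\sigma(q))$ from $\cT^{[p]}\times Q_{K}$ to this contracted product is birational. By Theorem \ref{TZ}, the torsor $\cT^{[p]}$ is $K$-rational, of dimension $8$. By \eqref{Q}, the generic fibre is $K$-rational.

So $Y$ is birational to both $V\times\PP^{24}$ and $V'\times\PP^{24}$, and Proposition \ref{criterion} is proved. $\Box$

\subsection{The cubic surfaces $\Sigma(c,m)$.}

Let $k$ be a field containing $\CC$, let $c\in k\setminus\{0,1\}$ and $m\in k^{*}$. We take two variables $z,w$ and the forms $l=w$, $g=w(cw^{2}-mz^{2})$. We get the surface
\[
\Sigma(c,m)=\{u_{1}u_{2}u_{3}=w(cw^{2}-mz^{2}),\quad u_{1}+u_{2}+u_{3}=3w\}.
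\]
Its dual is $\Sigma(1-c,-m)$, and both are smooth by Lemma \ref{smooth}. The plane $\{w=0\}$ cuts it along the three $k$-lines $L_{i}=\{w=u_{i}=0\}$. Let $V(c,m)$ be the surface obtained by contracting $L_{3}$.

\begin{prop}\label{lattice}
The surface $V=V(c,m)$ satisfies Hypothesis \ref{hyp}.
\end{prop}

\begin{proof}
It is a smooth quartic del Pezzo surface, and the image of $L_{3}$ is a $k$-point. The planes $u_{1}=tw$ through $L_{1}$ define a conic bundle on $\Sigma=\Sigma(c,m)$. With $v=u_{2}-u_{3}$, its fibre at $t$ is
\[
tv^{2}-4mz^{2}=\bigl(t(t-3)^{2}-4c\bigr)w^{2}.
\]
As $c\neq0,1$, the polynomial $t(t-3)^{2}-4c$ has three distinct roots $\theta_{1},\theta_{2},\theta_{3}$, all different from $0$ and $3$. The five singular fibres are $L_{2}+L_{3}$, at infinity, and the fibres at $0,\theta_{1},\theta_{2},\theta_{3}$. Let $\delta=\sqrt{mc}$. Since $\theta_{i}=4c/(\theta_{i}-3)^{2}$, the components of the last four fibres are:
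\[
C_{0}^{\pm}:\ \delta z=\pm cw,\qquad C_{i}^{\pm}:\ cv=\pm\delta(\theta_{i}-3)z\quad(i=1,2,3).
\]
Let $M\subset\Pic\overline{\Sigma}$ be generated by
\[
r_{0}=C_{0}^{+}-C_{0}^{-},\qquad r_{i}=C_{i}^{+}-C_{0}^{+}\quad(i=1,2,3).
\]
An element $\tau$ of the Galois group of $k$ permutes the indices $1,2,3$, fixes the index $0$, and multiplies $\delta$ by a sign $\chi(\tau)$. All the classes $C_{i}^{+}+C_{i}^{-}$ are equal to the class $f$ of a fibre, hence
\begin{equation}\label{action}
\tau(r_{i})=\chi(\tau)\,r_{\tau(i)}\qquad(0\leq i\leq3).
\end{equation}

A section of the conic bundle, together with $L_{2},f,C_{0}^{+},\dots,C_{3}^{+}$, gives a basis of $\Pic\overline{\Sigma}$. We have $fL_{1}=2$ and $C_{i}^{+}L_{1}=1$, so $M$ is the orthogonal of $L_{1}$ in $\langle f,C_{0}^{+},\dots,C_{3}^{+}\rangle$. It is therefore a saturated submodule, with basis $r_{0},\dots,r_{3}$. It is orthogonal to $L_{1},L_{2},L_{3}$, whose intersection matrix is invertible. Thus $M$ and these three Galois invariant classes span $\Pic\overline{\Sigma}\otimes\mathbb{Q}$. As $\Pic\overline{V}=L_{3}^{\perp}$, we obtain an exact sequence
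\[
0\rightarrow M\rightarrow\Pic\overline{V}\rightarrow\ZZ^{2}\rightarrow0,
\]
with trivial action on $\ZZ^{2}$. Its dual is a sequence of tori $1\rightarrow\mathbb{G}_{m}^{2}\rightarrow T\rightarrow T_{M}\rightarrow1$. By Hilbert's Theorem 90, $T$ is birational to $T_{M}\times\mathbb{G}_{m}^{2}$ and $H^{1}(K,T)$ embeds in $H^{1}(K,T_{M})$.

Let $T_{1}$ be the torus $\{\xi_{1}^{2}-mc\,\xi_{2}^{2}=1\}$ and let $A=k[t]/(t(t-3)^{2}-4c)$. By \eqref{action},
\[
T_{M}\simeq T_{1}\times R_{A/k}T_{1}.
\]
The curve $T_{1}$ is rational, and so is its Weil restriction. Finally, $T_{M}$ becomes quasi-trivial over $k(\delta)$, so $H^{1}(K,T_{M})$ is killed by $2$.
\end{proof}

\subsection{The Duality Theorem.}

From now on the base field is $\CC$.

\begin{thm}\label{duality}
(Duality Theorem). Let $F=F(g,l)$ be a smooth cubic of dimension $n\geq3$. Then $F\times\PP^{24}$ is birational to $F^{\dagger}\times\PP^{24}$.
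\end{thm}

\begin{proof}
If $l=0$, then $g^{\dagger}(z)=g(-z)$ and $F^{\dagger}\simeq F$. Suppose that $l\neq0$. Since $n\geq3$, the forms $g$ and $l$ have a common zero in $\PP^{n-1}$. We choose coordinates in which $l=z_{1}$ and this zero is $(0:\dots:0:1)$. Then
\[
g=g_{1}z_{n}^{2}+g_{2}z_{n}+g_{3},
\]
where $g_{i}$ is a form of degree $i$ in $z_{1},\dots,z_{n-1}$. We have $g_{1}\neq0$ because $g$ is nonsingular.

We work in the chart $z_{1}=1$ and put $k=\CC(z_{2},\dots,z_{n-1})$. Completing the square, with $z=z_{n}+g_{2}/(2g_{1})$, we find
\[
g=c-mz^{2},\qquad g^{\dagger}=1-c+mz^{2},
\]
where $c\in k$ and $m=-g_{1}\in k^{*}$. The forms $g$ and $g^{\dagger}$ are nonsingular in at least three variables, hence irreducible, and they remain irreducible in $k[z]$ by Gauss's Lemma. Thus $c\neq0,1$.

The function fields of $F$ and $F^{\dagger}$ are then those of the $k$-surfaces $V(c,m)$ and $V(1-c,-m)$. By Lemma \ref{smooth} b), applied over $k$, each of these surfaces dominates the other with degree $3$. We conclude by Propositions \ref{lattice} and \ref{criterion}.
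\end{proof}

To finish the proof of Theorem \ref{main} A), take $n=3$ and a general pair $(g,l)$. The curves $\{g=0\}$ and $\{g^{\dagger}=0\}$ are not isomorphic. Otherwise the $j$-invariant, a rational function on the space of ternary cubics, would be invariant under translation by every cube $l^{3}$; as the cubes generate this space, it would be constant.

Since $g$ has a finite stabilizer and $l$ is general, Lemma \ref{allcurves} applies. The Fano surface of $F$ thus contains no curve isomorphic to $\{g^{\dagger}=0\}$, whereas that of $F^{\dagger}$ does. Hence $F$ and $F^{\dagger}$ are not isomorphic, and by \cite{CG} they are not birational.

\subsection{Two families of stably rational cubics.}

We use the following result of \cite{BCSS}, in the sharpened form due to Shepherd-Barron \cite{SB}:

\begin{thm}\label{BCSS}
Let $k$ be a field of characteristic $0$ and let $P\in k[s]$ be an irreducible cubic polynomial whose discriminant is $d$ modulo squares. The product of $\PP^{2}$ with the surface $\{\xi_{1}^{2}-d\xi_{2}^{2}=P(s)\}$ is $k$-rational.
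\end{thm}

\begin{thm}\label{strat}
Let $n\geq3$. Let $r$ be a cubic form and $l'$ a linear form in $z_{2},\dots,z_{n}$, such that the cubic
\[
F=\{x^{3}+y^{3}+z_{1}^{3}+r=3xy(z_{1}+l')\}\hookrightarrow\PP^{n+1}
\]
is smooth. Then $F\times\PP^{2}$ and $F^{\dagger}\times\PP^{24}$ are rational.
\end{thm}

\begin{proof}
By Theorem \ref{duality}, it is enough to treat $F$. By \eqref{xy}, we have $F=F(g,l)$ with $l=z_{1}+l'$ and $g=l^{3}-z_{1}^{3}-r$. Lemma \ref{smooth} shows that $r$ is nonsingular and that $l'\neq0$.

We work in the chart $l'=1$ and regard $r$ as an element of the function field $k$ of the space $\PP^{n-2}$ with coordinates $z_{2},\dots,z_{n}$. Then $F$ is birational to the $k$-surface
\[
u_{1}u_{2}u_{3}=3l^{2}-3l+1-r,\qquad u_{1}+u_{2}+u_{3}=3l.
\]
With $t=u_{1}$ and $v=u_{2}-u_{3}$, this surface is the conic bundle
\[
tv^{2}=(9t-12)\,l^{2}+(12-6t^{2})\,l+t^{3}-4+4r.
\]
Let $R(t)=(t-1)^{3}-r(3t-4)$. Completing the square in $l$, we obtain:
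\[
\bigl((9t-12)\,l+6-3t^{2}\bigr)^{2}-3t(3t-4)\,v^{2}=12R(t).
\]
Complex constants are squares, so the class of this conic in the Brauer group of $k(t)$ is the quaternion symbol $(t(3t-4),R)$.

The symbols $(t,t)=(t,-1)$ and $(3t-4,t)=(1-\frac{3t}{4},\frac{3t}{4})$ are trivial. Our class is thus equal to $(t(3t-4),tR)$. Let $d=4r-1$. The identity
\[
4tR(t)=\bigl(t(2t-3)\bigr)^{2}-d\,t(3t-4)
\]
shows that $(d\,t(3t-4),tR)$ is trivial. Our class is therefore $(d,tR)$.

Two conics with the same Brauer class are isomorphic. Putting $s=1/t$, we see that $F$ is birational to the $k$-surface
\[
\xi_{1}^{2}-d\,\xi_{2}^{2}=P(s),\qquad P(s)=s^{3}R(1/s).
\]
As $R(0)=d\neq0$, the polynomial $P$ has degree $3$ and the same discriminant as $R$. Now $R(t+1)=t^{3}-3rt+r$ has discriminant $27r^{2}d$. It is irreducible, by Eisenstein's criterion along a component of the reduced divisor $\{r=0\}$ other than $\{l'=0\}$. We conclude by Theorem \ref{BCSS}, the field $k$ being purely transcendental over $\CC$.
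\end{proof}

Let us deduce Theorem \ref{main} B). For $n=3$, $r=z_{2}^{3}+z_{3}^{3}$ and $l'=\alpha z_{2}+\beta z_{3}$, the cubics $F$ and $F^{\dagger}$ are \eqref{fam1} and \eqref{fam2}. Here $g^{\dagger}$ is the Fermat form and
\[
g=3l'\Bigl(z_{1}+\frac{l'}{2}\Bigr)^{2}+\frac{l'^{3}}{4}-r.
\]
For $(\alpha,\beta)$ general, $(r,l')$ is, up to a change of variables, a general pair of binary forms. So $g=0$ is the Weierstrass equation of a general elliptic curve, and in particular both cubics are smooth. Since the Fermat form has a finite stabilizer, paragraph \ref{fano} shows that each family has $2$ moduli.

An order $2$ reflection preserving the Fermat form exchanges two variables, up to third roots of unity. It does not preserve $l$ when $1,\alpha^{3},\beta^{3}$ are distinct. By Lemma \ref{allcurves}, the Fano surface of a general cubic \eqref{fam1} then contains no elliptic curve with $j=0$. The Fano surface of every smooth cubic \eqref{fam2} contains such a curve. Hence the two families are distinct.

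\begin{rem}
The surfaces of Theorem \ref{BCSS} are those of type $I_{0}$ in \cite{TZ}. The introduction of that paper reports, from unpublished notes, that this type does not arise from smooth cubic threefolds. The computation above shows that it does. An explicit example is
\[
x^{3}+y^{3}+z_{1}^{3}+z_{2}^{3}+z_{3}^{3}=3xy(z_{1}+z_{2}),
\]
which is smooth by Lemma \ref{smooth}, since $g=3z_{1}z_{2}(z_{1}+z_{2})-z_{3}^{3}$.
\end{rem}

\section{Cubics associated to isogenous elliptic curves.}

Let $h$ be a nonsingular cubic form in $n-1\geq2$ variables $w_{1},\dots,w_{n-1}$. For an elliptic curve $E$ with plane model $\{f=0\}$, the smooth cubic
\[
F_{E,h}=\{f(x,y,z)+h(w)=0\}\hookrightarrow\PP^{n+1}
\]
depends, up to isomorphism, only on $E$ and $h$. For $n=3$ it is the cubic $F_{E}$ of the introduction, and it is the Fermat cubic threefold when moreover $j(E)=0$.

\begin{thm}\label{isogeny}
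Let $E\rightarrow E'$ be an isogeny whose degree is a power of $3$. Then $F_{E,h}\times\PP^{24}$ is birational to $F_{E',h}\times\PP^{24}$.
\end{thm}

\begin{proof}
The isogeny is a composition of isogenies of degree $3$, so we can suppose that $E'=E/H$ with $H$ of order $3$. The translations by $E[3]$ act on a plane model of $E$ through the Heisenberg group (see \cite{AD}). In a standard basis for this group that diagonalizes $H$, we have
\[
f=x^{3}+y^{3}+z^{3}-3\lambda xyz
\]
and $H$ is generated by $(x:y:z)\mapsto(\omega x:\omega^{2}y:z)$.

By \eqref{xy}, the cubic $F_{E,h}$ is $F(g,l)$ with $l=\lambda z$ and $g^{\dagger}=z^{3}+h$. Thus $g=(\lambda^{3}-1)z^{3}-h$, and the dual cubic is
\[
\{f'(x,y,z)+h(-w)=0\},\qquad f'=x^{3}+y^{3}+(\lambda^{3}-1)z^{3}-3\lambda xyz.
\]
The restriction of the map \eqref{psi} to $\{w=0\}$ identifies the curve $\{f'=0\}$ with $E/H$. The dual cubic is therefore $F_{E',h}$, and Theorem \ref{duality} applies.
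\end{proof}

The duality is an involution, but $F_{E,h}$ has a dual for each of the four subgroups $H$. This is why the equivalence classes are infinite:

\begin{cor}\label{dense}
Let $E$ be an elliptic curve. The invariants $j(E')$ of the curves $E'$ such that $F_{E'}\times\PP^{24}$ is birational to $F_{E}\times\PP^{24}$ are dense in $\CC$ for the usual topology. Among these cubics $F_{E'}$, infinitely many are pairwise non-birational.
\end{cor}

\begin{proof}
Let $E=\CC/(\ZZ+\ZZ\tau)$. For $\gamma\in SL_{2}(\ZZ[\frac{1}{3}])$, the curve with period $\gamma\tau$ is linked to $E$ by an isogeny whose degree is a power of $3$. The group $SL_{2}(\ZZ[\frac{1}{3}])$ is dense in $SL_{2}(\mathbb{R})$, so the orbit of $\tau$ is dense in the upper half plane. This proves the first assertion.

The section $\{v+w=0\}$ of $F_{E'}$ is a cone over $E'$, so $E'$ lies on the Fano surface of $F_{E'}$. A Fano surface contains at most $30$ elliptic curves \cite{CG}, \cite{R}. Hence the cubics $F_{E'}$ fall into infinitely many isomorphism classes, and by \cite{CG} into infinitely many birational classes.
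\end{proof}

This completes the proof of Theorem \ref{main}. When $j(E)=0$, the curves $E'$ of Theorem \ref{isogeny} have complex multiplication by $\mathbb{Q}(\omega)$. By \cite[\S4]{R}, the intermediate Jacobians of the cubics $F_{E'}$ that we have shown to be stably birational to the Fermat cubic are thus all isomorphic to products of elliptic curves.

\end{document}
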